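\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,url}
\usepackage[margin=1.1in]{geometry}

\newcommand\HH{\mathbb{H}}
\newcommand\calp{\mathcal{P}}
\newcommand\calb{\mathcal{B}}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{CellThm}{Theorem \ref{cell}}
\newtheorem*{DensityThm}{Theorem \ref{density}}
\newtheorem*{ManifoldThm}{Theorem \ref{manifolds}}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\CellStatement{In any packing of $\HH^3$ by balls of radius $r_*$, every Voronoi cell has volume at least $v_*$. A cell has volume $v_*$ if and only if it is congruent to $\calp$.}

\newcommand\DensityStatement{The optimal density of packings of $\HH^3$ by balls of radius $r_*$ is
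\[ d_*=\frac{\pi(\sinh 2r_*-2r_*)}{v_*}=0.78902\ldots. \]
Exactly one isometry-invariant probability measure on packings attains it, and this measure is supported on the congruent copies of the periodic packing $\calb$.}

\newcommand\ManifoldStatement{If a complete hyperbolic three-manifold $M$ contains $k$ disjoint embedded balls of radius $r\geq r_*$, then $\vol M\geq kv_*$. Equality holds if and only if $r=r_*$ and the balls lift to a packing congruent to $\calb$. It holds for infinitely many closed orientable manifolds, including one with $k=7$. For each of these, the maximal density of a packing by $k$ equal balls is $d_*$.}

\begin{document}

\title{A sharp bound for ball packings of hyperbolic three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We solve the sphere packing problem in hyperbolic three-space for balls of one particular radius, $0.80703\ldots$. The optimal density is $0.78902\ldots$, and the optimal packing is periodic and unique. This gives a volume bound for hyperbolic three-manifolds containing $k$ disjoint balls, which is attained by infinitely many closed manifolds.\end{abstract}

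\maketitle

A \textit{packing} in this paper is a family of pairwise disjoint open balls of a common radius, in hyperbolic space or embedded in a hyperbolic manifold. The \textit{Voronoi cell} of one of the balls is the set of points at least as close to its center as to any other center. Density needs some care in $\HH^n$, and we follow Bowen--Radin \cite{BR1,BR2}. The \textit{density} of an isometry-invariant probability measure on packings is the probability that a fixed point is covered, and the \textit{optimal density} for radius $r$ is the supremum over such measures. A packing of a closed manifold determines an invariant measure, whose density is the fraction of the manifold that the balls fill. Our subject is the hyperbolic version of Kepler's problem (cf.~\cite{Asimov}):

\begin{question}\label{broad} For a given $r>0$, what is the optimal density of packings of $\HH^3$ by balls of radius $r$, and which packings attain it?\end{question}

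In Euclidean space the radius plays no role. Hales settled the three-dimensional problem there \cite{Hales}, and dimensions $8$ and $24$ were settled in \cite{Viazovska} and \cite{CKMRV}. The smallest Voronoi cell in $\mathbb{R}^3$ is the regular dodecahedron, by a separate theorem of Hales--McLaughlin \cite{HM}. Both three-dimensional proofs rely on extensive computer calculation.

In hyperbolic space the standard tool is the simplex bound, proved by B\"or\"oczky--Florian in $\HH^3$ \cite{BF} and by B\"or\"oczky in general \cite{Bor}. It says that a ball fills no more of its Voronoi cell than $n+1$ mutually tangent balls fill of the regular simplex spanned by their centers. This is sharp when the simplex tiles space, which happens for a sequence of radii in $\HH^2$ and for one radius in $\HH^4$. Bavard applied it to find the largest disk on a closed surface of given genus \cite{Bavard}. DeBlois \cite{DeB} asked for the densest packing of a constant-curvature manifold by $k$ equal balls. He gave bounds for all finite-area hyperbolic surfaces and showed them to be sharp under a divisibility condition on $k$.

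No compact regular tetrahedron tiles $\HH^3$, since its dihedral angle lies strictly between $2\pi/6$ and $2\pi/5$. The simplex bound is attained there only in the limiting case of horoballs. Linear programming bounds are also available \cite{CZ,Wack}, but I know of no finite radius at which they are sharp. On the side of constructions, Moln\'ar--Szirmai searched the orbits of complete orthoscheme groups and conjectured that the best density they found, $0.77147\ldots$, is maximal among all ball packings of $\HH^3$ \cite{MS}. As far as I am aware, Question \ref{broad} has not been answered for any $r$. See also \cite[\S 1.3]{BMP}, where the existence of unique periodic optimizers in the plane is among the facts not known to extend to higher dimensions.

This paper answers the question for one radius. Define $r_*=0.80703\ldots$ by requiring $\cosh 2r_*$ to be the positive root of
\[ 4x^3-8x^2-6x-1. \]
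At this radius, $24$ balls touching a central ball in the directions of the vertices of a snub cube just touch their neighbors. Let $\calp$ be the Voronoi cell of the central ball. It is a \textit{pentagonal icositetrahedron}, with $24$ congruent faces and volume $v_*=3.17729\ldots$. The first main result is a sharp local bound.

\begin{CellThm}\CellStatement\end{CellThm}

Unlike the Euclidean dodecahedron, $\calp$ tiles space. The balls inscribed in the tiles form a periodic packing $\calb$, whose centers are the vertices of a honeycomb with four regular tetrahedra and one regular octahedron around each edge. I claim no novelty for this honeycomb. I recall it from informal lists of non-Wythoffian uniform honeycombs, in connection with the work of W.~Krieger. Lacking a published reference, I construct it in Section \ref{sharp}. Together with Theorem \ref{cell} it gives:

\begin{DensityThm}\DensityStatement\end{DensityThm}

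For comparison, the simplex bound at this radius is about $0.8044$. Since $d_*>0.77147\ldots$, the packing $\calb$ is also a counterexample to the conjecture of \cite{MS}. The last main result answers DeBlois's question \cite[Question 0.1]{DeB} in infinitely many three-dimensional cases.

\begin{ManifoldThm}\ManifoldStatement\end{ManifoldThm}

The proof of Theorem \ref{cell} occupies Sections \ref{decomp} and \ref{corners}, and it borrows several ideas. We cut a cell into orthoschemes, as Rogers \cite{Rogers} and B\"or\"oczky--Florian did, and estimate one face at a time, as Muder did \cite{Muder}. We first truncate the cell at the circumradius of the octahedron, the analog of the truncation at $\sqrt2$ used by Hales and by Marchal \cite{Marchal}. The faces cannot be treated independently, because some have higher density than those of $\calp$. We correct for this by moving volume between the three faces at each vertex, in amounts that sum to zero. The corrected contribution of a corner of a face then has two lower bounds in terms of its central angle. One handles faces with at most five significant corners, and the other handles those with at least six. This use of integrality is modeled on Robinson's solution of Tammes' problem for $24$ points \cite{Robinson}, although we do not use his theorem.

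No computer search is involved. The numerical inputs are two one-variable integrals and the values of elementary functions at specified points.

Question \ref{broad} remains open at other radii. Bowen--Radin showed that a periodic packing can be optimal for only countably many \cite{BR1}, which suggests the first question below. The second asks for a three-dimensional counterpart of Bavard's extremal surfaces.

\begin{question} Is $r_*$ the only radius at which a periodic packing of $\HH^3$ is optimal?\end{question}

\begin{question} For which $k$ is the bound of Theorem \ref{manifolds} attained? In particular, is it attained for $k=1$?\end{question}

\section{Decompositions of Voronoi cells}\label{decomp}

In this section we divide the faces of a Voronoi cell into corners and give each corner a score. We then deduce Theorem \ref{cell} from two estimates on scores, which are proved in Section \ref{corners}.

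We start with some constants. A snub cube projects to a tiling of the unit sphere by $32$ equilateral triangles and $6$ squares, of side length $\phi$ say, with four triangles and one square at each vertex. Let $2\alpha_0$ and $2\alpha_1$ be the angles of the triangles and squares. Then
\[ \cos2\alpha_0=\cos^2\alpha_1=\frac{\cos\phi}{1+\cos\phi}=:\tau,\qquad 4\alpha_0+\alpha_1=\pi. \]
Thus $\tau=(2\tau^2-1)^2$, which gives $4\tau^3+4\tau^2=1$. It follows that $C:=\tau/(1-2\tau)$ equals $\cosh2r_*$. Put
\[ a_0=\tanh^2r_*=\frac{C-1}{C+1},\quad D=\frac{C-1}{C},\quad b_0=\frac{2}{1/a_0+1/D},\quad c_0=\frac{3}{1/a_0+2/D},\quad L=D-a_0. \]
One checks that $\cos\phi=a_0/D$, that $b_0=a_0+\tau L$, and that $c_0=a_0+\tau L\sec^2\alpha_0$. Here and below, decimal values are rounded to the last digit shown:
\[ \begin{array}{llll}
\tau=0.419643, & \alpha_0=0.568872, & \alpha_1=0.866105, & L=0.170867,\\
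a_0=0.446157, & b_0=0.517860, & c_0=0.547173, & D=0.617024.
\end{array} \]

Let $V$ be a Voronoi cell of a packing by balls of radius $r_*$. We work in the Klein model, with the center of $V$ at the origin $O$. Norms, inner products, areas and angles within a face are Euclidean, while volumes are hyperbolic. The bisector between $O$ and a center at distance $2\ell$ in the unit direction $u$ is the plane $x\cdot y=1$, where $y=u\coth\ell$. Let $U=\{|x|^2<D\}$, and let $\Pi_i=\{x\cdot y_i=1\}$ be the finitely many bisectors that meet $U$. Thus $1/D<|y_i|^2\leq1/a_0$.

\begin{lemma}\label{obtuse} If $i\neq j$ then $y_i\cdot y_j\leq1/D$.\end{lemma}

\begin{proof} Put $A=|y_i|^2$ and $B=|y_j|^2$. By the hyperbolic law of cosines, the two centers are at least $2r_*$ apart if and only if
\[ 4\,y_i\cdot y_j\leq(A+1)(B+1)-C(A-1)(B-1). \]
The right side is non-decreasing in each variable for $A,B\leq(C+1)/(C-1)=1/a_0$. At $A=B=1/a_0$ it equals $4/D$.\end{proof}

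\begin{lemma}\label{structure} The cell $V$ has the following properties.
\begin{enumerate}[\rm(1)]
\item The point $F$ of $\Pi_i$ nearest to $O$ lies in the interior of a face of $V$, and $|F|^2\geq a_0$.
\item If $\Pi_i\cap\Pi_j$ meets $U$, for $i\neq j$, then its point $E$ nearest to $O$ lies in the interior of an edge of $V$, and $|E|^2\geq b_0$.
\item A vertex $P$ of $V$ in $U$ lies on exactly three bisectors, and $|P|^2\geq c_0$.
\end{enumerate}\end{lemma}

\begin{proof} We have $F=|F|^2y_i$, so $F\cdot y_j\leq|F|^2/D<1$ for $j\neq i$. Next, $E=sy_i+ty_j$ with $s,t>0$, because $y_i\cdot y_j$ is less than both $|y_i|^2$ and $|y_j|^2$. Since $s+t=|E|^2$, we get $E\cdot y_l\leq|E|^2/D<1$ for $l\neq i,j$.

If $P\in U$ lies on $\Pi_i$ and $\Pi_j$, the projections of $y_i$ and $y_j$ to $P^\perp$ have inner product $y_i\cdot y_j-1/|P|^2<0$. A plane contains at most three vectors with pairwise negative inner products, so $P$ lies on at most three bisectors. Finally, a point $x$ on $q$ of the planes satisfies
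\[ q^2\leq|x|^2\,\Big|\sum y_i\Big|^2\leq|x|^2\left(\frac q{a_0}+\frac{q(q-1)}D\right). \]
The cases $q=1,2,3$ give the three lower bounds.\end{proof}

We call the points $F$ and $E$ the \textit{feet} of their faces and edges. A truncated face $V\cap\Pi_i\cap\overline U$ is bounded by segments and circular arcs. Join its foot $F$ to the foot $E$ and to each endpoint $P$ of every segment. This divides it into circular \textit{sectors} and right triangles $FEP$, which we call \textit{flags}. For a flag we write
\[ a=|F|^2,\qquad b=|E|^2,\qquad c=|P|^2. \]
Let $\alpha$ be its angle at $F$, and let $\pi/2-\delta$ be the dihedral angle of the tetrahedron $OFEP$ along $OP$. Elementary trigonometry gives
\begin{equation}\label{angles} \cos^2\alpha=\frac{b-a}{c-a},\qquad\tan\delta=\sqrt{a/c}\,\tan\alpha,\qquad\sin\delta=\sqrt{a/b}\,\sin\alpha. \end{equation}

A \textit{corner} is the pair of flags lying between two consecutive edge feet of a face. They have the same $a$ and the same $c$: either they share a vertex $P\in U$, or $c=D$ for both. We mark the data of the second flag with primes, and put
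\[ \theta=\alpha+\alpha',\qquad\Delta=\delta+\delta'. \]

\begin{lemma}\label{constraints} Every flag and every corner of $V$ satisfy, respectively,
\begin{align} b-a&\geq\frac{(D-a)^2}{D^2/a_0-a},\label{edge bound}\\ \tan\alpha\tan\alpha'&\geq\frac{D-c}{D-a}.\label{product}\end{align}\end{lemma}

\begin{proof} In $\Pi_i$, the line $\Pi_i\cap\Pi_j$ has outward normal $\bar y_j=y_j-s_jy_i$, where $s_j=F\cdot y_j\leq a/D$. Its distance from $F$ is $p_j=(1-s_j)/|\bar y_j|$. Thus $p_j^{-2}\leq(1/a_0-s_j^2/a)/(1-s_j)^2$. The right side increases with $s_j$, and putting $s_j=a/D$ gives (\ref{edge bound}).

Inequality (\ref{product}) is trivial if $c=D$. Otherwise let $\Pi_j$ and $\Pi_l$ be the other bisectors through $P$. By Lemma \ref{obtuse}, $\bar y_j\cdot\bar y_l\leq1/D-s_js_l/a$. Hence
\[ (1-s_j)(1-s_l)-(D-a)\,\bar y_j\cdot\bar y_l\ \geq\ \frac Da\Big(\frac aD-s_j\Big)\Big(\frac aD-s_l\Big)\geq0. \]
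Dividing by $|\bar y_j||\bar y_l|$ gives $(D-a)\cos\theta\leq p_jp_l=(c-a)\cos\alpha\cos\alpha'$, which is (\ref{product}).\end{proof}

\begin{example}\label{model} For $\calp$, the $y_i$ are the vertices of a snub cube with $|y_i|^2=1/a_0$. Adjacent vertices have $y_i\cdot y_j=1/D$, so the corresponding balls touch. Each face is a pentagon circumscribed about a circle centered at its foot, and every flag has $a=a_0$ and $b=b_0$. Eight flags in each face have $(c,\alpha,\delta)=(c_0,\alpha_0,\pi/6)$, and we call them \textit{tetrahedral}. The other two have $(c,\alpha,\delta)=(D,\alpha_1,\pi/4)$, and we call them \textit{octahedral}.

The cones from $O$ over these flags are the barycentric pieces of the regular tetrahedron and octahedron of edge length $2r_*$. These solids have $24$ and $48$ pieces, so their volumes satisfy $v_*=8v_T+v_O$. Schl\"afli's formula gives
\begin{align*}
v_T&=3\int_0^{2r_*}\Big(\cos^{-1}\frac{\cosh\ell}{1+2\cosh\ell}-2\alpha_0\Big)d\ell=0.269479,\\
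v_O&=6\int_0^{2r_*}\Big(\cos^{-1}\frac{-1}{1+2\cosh\ell}-2\alpha_1\Big)d\ell=1.02146.
\end{align*}\end{example}

Let $\lambda=v_*/4\pi=0.252841$, and define
\[ K(T)=1000\,\frac{\tanh^{-1}\sqrt T+2\lambda}{\sqrt T}. \]
(The factor $1000$ only keeps later numbers readable.) The ball $\{|x|^2\leq T\}$ has volume $v(T)=\frac12\big(\frac{\sqrt T}{1-T}-\tanh^{-1}\sqrt T\big)$ per unit solid angle, and differentiation shows that $K'(T)=1000\,T^{-3/2}(v(T)-\lambda)$. An area element $dA$ of a face subtends the solid angle $\sqrt a\,|x|^{-3}dA$ at $O$. For a region $\Sigma$ in a face, define
\[ I(\Sigma)=2\iint_\Sigma K'(|x|^2)\,dA,\qquad N(\Sigma)=\sqrt{a/a_0}\;I(\Sigma). \]
Then the volume of the cone over $\Sigma$ exceeds $\lambda$ times its solid angle by $\sqrt{a_0}\,N(\Sigma)/2000$. Therefore
\begin{equation}\label{excess} \vol(V\cap U)-v_*=\frac{\sqrt{a_0}}{2000}\sum_\Sigma N(\Sigma)+(v(D)-\lambda)\,\Omega, \end{equation}
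where $\Sigma$ runs over all flags and sectors, and $\Omega$ is the solid angle of $V\cap\partial U$. Here $v(D)>\lambda$. In polar coordinates about $F$, a sector of angle $\omega$ has $I=\omega(K(D)-K(a))$, and a flag has
\begin{equation}\label{polar} I=\int_0^\alpha\Big(K\big(a+(b-a)\sec^2t\big)-K(a)\Big)\,dt. \end{equation}

A tetrahedral flag has $N=-\epsilon$, where $\epsilon=0.65458$. Applying (\ref{excess}) to $\calp$ shows that an octahedral flag has $N=4\epsilon$ exactly. We set
\[ m_1=\frac{\epsilon}{\pi/5-\alpha_0}=11.011,\qquad m_2=\frac{\epsilon}{\alpha_0-\pi/6}=14.458,\qquad a_1=0.468. \]
Since $4\alpha_0+\alpha_1=\pi$, we also have $m_1(\alpha_1-\pi/5)=4\epsilon=m_2(\pi/3-\alpha_1)$. Table \ref{values} lists the values of $K$ that we need. The derivatives come from the identity $2TK'+K=1000/(1-T)$.

\begin{table}[ht]
\begin{tabular}{c|rrrrr}
$T$ & $a_0$ & $a_1$ & $b_0$ & $c_0$ & $D$\\ \hline
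$K$ & $1965.289$ & $1962.377$ & $1962.896$ & $1967.691$ & $1992.692$\\
$K'$ & $-179.00$ & $-88.33$ & $107.36$ & $219.91$ & $501.15$\\
$K''$ & $4255$ & $4058$ & $3842.5$ & $3853.5$ & $4307$
\end{tabular}
\medskip
\caption{The function $K$ and its derivatives.}\label{values}
\end{table}

\begin{lemma}\label{convex} On $[a_0,D]$ we have $3810\leq K''\leq4310$.\end{lemma}

\begin{proof} The power series of $T^{-1/2}\tanh^{-1}\sqrt T$ has positive coefficients, so $K^{(4)}\geq2000\lambda\cdot\frac{105}{16}D^{-9/2}>29000$. Thus $K''$ is convex, and the upper bound follows from its values at the endpoints. Since $K'''(b_0)=-1321$, Taylor's theorem at $b_0$ gives $K''\geq3842-1322^2/58000>3810$.\end{proof}

In particular $K$ decreases on $[a_0,a_1]$ and increases on $[b_0,D]$. Every sector has $N>0$, and a sector of angle $\omega$ with $a\leq a_1$ has $N>27\omega>m_1\omega$.

\begin{definition}\label{score} For a flag, put $n=(D-c)/L$ and $\Phi=\min\{32n,\,9.6\}$. The \textit{score} of the flag is
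\[ S=N+\Phi\cdot(\delta-\pi/6). \]
The score of a corner is the sum of the scores of its flags, and the score of a sector is $N$.\end{definition}

The next two results are proved in Section \ref{corners}.

\begin{proposition}\label{near} The score of a corner of $V$ with $a\leq a_1$ satisfies both of the following.
\begin{enumerate}[\rm(a)]
\item $S\geq m_1(\theta-2\pi/5)$, with equality only if both flags are tetrahedral or both are octahedral.
\item Either $S>m_1\theta$, or $S\geq m_2(\pi/3-\theta)$ with equality only if $\theta=2\alpha_0$.
\end{enumerate}\end{proposition}

\begin{proposition}\label{far} A corner of $V$ with $a\geq a_1$ has $S>0$.\end{proposition}

Granting these, we obtain the local bound.

\begin{theorem}\label{cell}\CellStatement\end{theorem}

\begin{proof} By Lemma \ref{structure}, exactly six flags meet at a vertex $P\in U$. They have the same $\Phi$. Their dihedral angles along $OP$ sum to $2\pi$, so $\sum(\delta-\pi/6)=0$. All other flags have $\Phi=0$. We may therefore replace $N$ by $S$ in (\ref{excess}), and it suffices to show that each truncated face has non-negative total score.

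If $a>a_1$, the total is positive by Proposition \ref{far}. Suppose that $a\leq a_1$, and let $q$ be the number of corners of the face with $S\leq m_1\theta$. The angles of all its corners and sectors sum to $2\pi$.

If $q\leq5$, apply Proposition \ref{near}(a) to these $q$ corners. Every other corner or sector scores more than $m_1$ times its angle, so the total is at least $m_1(2\pi-2\pi q/5)\geq0$. Equality requires that the face consist of five corners, each made of tetrahedral or of octahedral flags. By the angle sum exactly one is octahedral, so the cone over the face is congruent to the cone over a face of $\calp$.

If $q\geq6$, apply Proposition \ref{near}(b) instead. The other pieces have positive score, so the total is at least $m_2(q\pi/3-2\pi)\geq0$. The total is in fact positive, since $12\alpha_0>2\pi$ and so not all $q$ angles can equal $2\alpha_0$.

Hence $\vol V\geq v_*$. If equality holds, then $V\subset\overline U$ and every face is as in $\calp$. The convex hull of the $y_i$ then has regular faces, with four triangles and one square at each vertex. It is therefore a snub cube, and $V$ is congruent to $\calp$.\end{proof}

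\section{Bounding the score of a corner}\label{corners}

We will deform flags, so we now allow any triple $a_0\leq a<b<c\leq D$ with $b\geq b_0$ and $c\geq c_0$ as a flag. Its angles and score are defined by (\ref{angles}), (\ref{polar}) and Definition \ref{score}. A corner is any pair of flags with the same $a$ and $c$ that satisfies (\ref{product}). We first prove Proposition \ref{near} for $a=a_0$, then reduce the rest of it to that case, and finally prove Proposition \ref{far}.

\subsection{Faces that touch the ball} Throughout this subsection $a=a_0$. Put $w=1-n$, so that $c=a_0+Lw$. Then $0\leq n\leq n_0$ and $w_0\leq w\leq1$, where $n_0=\tan^2\alpha_0=0.408805$ and $w_0=2\tau/(1+\tau)$. We write
\[ g=L/a_0=0.382976,\qquad\kappa=\sqrt{c/a_0}=\sqrt{1+gw},\qquad h(w)=K(a_0+Lw)-K(a_0). \]
Thus $\tan\alpha=\kappa\tan\delta$, and $\kappa$ runs from $1.10744$ to $1.17600$. Table \ref{values} and Lemma \ref{convex} give
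\[ h(w_0)=2.403,\quad h(1)=27.403,\quad h'(\tau)=18.344,\quad h'(1)=85.63,\quad h''>111. \]
Formula (\ref{polar}) becomes $N=\int_0^\alpha h(w\cos^2\alpha\sec^2t)\,dt$.

For fixed $w$, the largest $\alpha$ occurs when $b=b_0$. We call this flag \textit{extreme} and mark its data with a subscript $+$, so that $\cos^2\alpha_+=\tau/w$. For $0\leq s\leq1$, the ratio $\cos\alpha/\cos s\alpha$ is non-increasing in $\alpha$. Hence every increasing function $f$ on $[\tau,1]$ satisfies
\begin{equation}\label{means} \frac1\alpha\int_0^\alpha f(w\cos^2\alpha\sec^2t)\,dt\ \geq\ \frac1{\alpha_+}\int_0^{\alpha_+}f(\tau\sec^2t)\,dt. \end{equation}

\begin{lemma}\label{five} A flag with $a=a_0$ has $S\geq m_1(\alpha-\pi/5)$, with equality only if it is tetrahedral or octahedral.\end{lemma}

\begin{proof} We begin with the extreme flags, parametrized by $\delta\in[\pi/6,\pi/4]$. Writing dots for derivatives in $\delta$, we have
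\[ \dot\alpha=\kappa,\qquad\dot w=2w\kappa\tan\alpha,\qquad\dot N=h(w)\kappa. \]
The function $J=N-m_1(\alpha-\pi/5)$ vanishes at both endpoints, and $\dot J=\psi(w)$ for $\psi=(h-m_1)\kappa$. Since $18<h'(w)\leq85.7-111n$,
\[ 0<\psi'(w)=h'\kappa+(h-m_1)\frac g{2\kappa}\leq104-130n. \]
In particular $\psi\geq\psi(w_0)=-9.53$. So $J+9.6(\delta-\pi/6)$ is positive for $\delta>\pi/6$.

We claim that $J+32n(\delta-\pi/6)$, which vanishes at both endpoints, is strictly concave. Its second derivative is
\begin{equation}\label{second} \dot w\,\big(\psi'(w)-64-32(\delta-\pi/6)\,\ddot w/\dot w\big). \end{equation}
Logarithmic differentiation gives
\[ \ddot w/\dot w\geq2\kappa\tan\alpha+2\kappa/\sin2\alpha\geq2\sqrt{(1+gw)(w/\tau-1)}+2\sqrt{1+gw}. \]
The last expression is concave in $w$. It equals $5.118$ at $n=0$ and $3.631$ at $n=n_0$, so it is at least $5.117(1-0.72n)$. Also $\ddot w>0$, so $\delta$ is concave in $w$ and $\delta-\pi/6\geq\frac\pi{12}(1-n/n_0)$. Thus
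\[ 32(\delta-\pi/6)\,\ddot w/\dot w\geq42.8(1-3.17n)>40-130n. \]
So (\ref{second}) is negative, as claimed. This proves the lemma for extreme flags.

Now take any flag, and put $s=\alpha/\alpha_+$. By (\ref{means}), $N\geq sN_+$. At fixed $w$ we have $d\delta/d\alpha=\sin2\delta/\sin2\alpha$. This is at most $1$ if $\alpha\leq\pi/4$, and otherwise at most $1/\sin2\alpha_1<1.02$. Since $\alpha_+-\delta_+\leq\alpha_1-\pi/4<0.081$, we get
\[ s\delta_+-\delta\leq(1-s)(1.02\,\alpha_+-\delta_+)\leq0.1(1-s). \]
Consequently
\[ S-m_1(\alpha-\pi/5)\geq s\big(S_+-m_1(\alpha_+-\pi/5)\big)+(1-s)\big(m_1\pi/5-9.6(\pi/6+0.1)\big). \]
The coefficient of $1-s$ exceeds $0.9$, which completes the proof.\end{proof}

For the second bound we first consider \textit{tight} corners, those with $\tan\alpha\tan\alpha'=n$. Write $\theta_0=2\alpha_0$.

\begin{lemma}\label{tight} A tight corner with $a=a_0$ and $\theta<\theta_0$ satisfies
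\[ S^-:=N+N'+\Phi\min\{0,\Delta-\pi/3\}\ >\ \begin{cases}m_2(\pi/3-\theta)&\text{if }\theta\geq0.6,\\ m_1\theta&\text{if }\theta\leq0.6.\end{cases} \]\end{lemma}

\begin{proof} We bound $S^-$ below by an elementary function of $\theta$ and $n$, and then treat four ranges of $\theta$.

\smallskip\noindent\textit{The range of $n$.} Tightness is equivalent to
\begin{equation}\label{difference} w\cos(\alpha-\alpha')=(1+n)\cos\theta. \end{equation}
So $0<n\leq\nu$, where $\nu=\tan^2(\theta/2)$. The numbers $\xi=w\cos^2\alpha$ and $\xi'=w\cos^2\alpha'$ are at least $\tau$. They satisfy $\xi\xi'=\cos^2\theta$ and $(1-\xi)(1-\xi')=n\sin^2\theta$. For fixed $\theta$, the last product is least when one of them equals $\tau$. Hence
\[ n\geq(1-\tau)\big(1-(1/\tau-1)\cot^2\theta\big). \]
The right side is increasing and concave. It vanishes at $\alpha_1$ and equals $0.3128$ at $\pi/3$. Therefore
\begin{equation}\label{n lower} n\geq1.72(\theta-\alpha_1)\ \text{ if }\alpha_1\leq\theta\leq\pi/3,\qquad n\geq0.312\ \text{ if }\theta\geq\pi/3. \end{equation}

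\smallskip\noindent\textit{The angle $\Delta$.} Since $\kappa^2-n=(1+g)(1-n)$, the addition formula gives $\tan\Delta=\kappa\tan\theta/(1+g)$. For fixed $\theta$ this is least at $n=\nu$. There $\Delta=2\tan^{-1}(\sqrt\nu/\kappa)$, with $\kappa^2=1+g-g\nu$. This function of $\theta$ equals $\pi/3$ at $\theta_0$. Its derivative is $(1+g)/\big(\kappa(1+g\cos\theta)\big)$, which increases with $\theta$ and equals $1.0759$ at $\theta_0$. Thus
\begin{equation}\label{payment} \min\{0,\Delta-\pi/3\}\geq-1.076(\theta_0-\theta). \end{equation}

\smallskip\noindent\textit{The integrals.} Write $h(w)=55.5w^2-28.25w+R(w)$. Then $R'(\tau)=0.013$ and $R''>0$, so $R$ increases on $[\tau,1]$. Also $R(1)=0.153$. The quadratic part of $h$ contributes
\[ 55.5\,w^2\big(\tfrac13\sin2\alpha+\tfrac1{12}\sin4\alpha\big)-14.125\,w\sin2\alpha \]
to $N$. By (\ref{difference}), its contributions to the two flags sum to
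\[ X(\theta,n)=\sin\theta\cos\theta\,\big(-9.75+8.75n-55.5n^2+37(1+n)^2\cos^2\theta\big). \]
Let $\rho(n)$ be the right side of (\ref{means}) for $f=R$. It decreases with $n$, and (\ref{means}) and (\ref{payment}) give
\begin{equation}\label{master} S^-\geq X(\theta,n)+\rho(n)\,\theta-1.076\,\Phi\cdot(\theta_0-\theta). \end{equation}
The end values $\rho_0=\rho(n_0)$ and $\rho_1=\rho(0)$ come from the tetrahedral and octahedral flags. So we have the exact identities
\begin{equation}\label{exact} X(\theta_0,n_0)+\rho_0\theta_0=-2\epsilon,\qquad X(\alpha_1,0)+\rho_1\alpha_1=4\epsilon, \end{equation}
which give $\rho_0=-0.3083$ and $\rho_1=-0.2685$. We also have
\begin{equation}\label{rho} \rho(n)\geq\rho_1-0.35n. \end{equation}
For $n\geq0.12$ this follows from $\rho\geq\rho_0$. For $n\leq0.12$ we have $\alpha_+>\pi/4$, and so
\[ |\rho'(n)|=\frac{R(w)-\rho}{\alpha_+}\cdot\frac{\cot\alpha_+}{2w}<\frac{0.462}{0.785\cdot1.76}<0.35. \]

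\smallskip\noindent\textit{Case 1: $\pi/3\leq\theta<\theta_0$.} Here $\partial X/\partial n\leq\sin\theta\cos\theta\,(27.25-92.5n)$, which is negative for $n\geq0.312$. So by (\ref{n lower}),
\[ X(\theta,n)\geq X(\theta,\nu)=\sin\theta\cos\theta\;Q(\nu),\qquad Q(\nu)=27.25-65.25\nu-18.5\nu^2. \]
Using $\Phi\leq9.6$ in (\ref{master}), we find that $S^--m_2(\pi/3-\theta)$ is at least
\[ f_1(\theta)=X(\theta,\nu)+\rho_0\theta-10.33(\theta_0-\theta)-m_2(\pi/3-\theta). \]
By (\ref{exact}), $f_1(\theta_0)=0$. Moreover
\[ -f_1'(\theta)\geq-Q(\nu)\cos2\theta+2\nu\cos\theta\,(65.25+37\nu)-24.49. \]
The middle term increases with $\theta$, since $\cos\theta>\sqrt2-1$. It exceeds $25.8$ at $\nu=1/3$ and $26.9$ at $\nu=3/8$. The first term is positive for $\nu\leq3/8$, and it is always at least $-Q(n_0)\cos2\theta_0>-1.64$. Hence $f_1'<0$, and $f_1(\theta)>0$.

\smallskip In the remaining cases we use $\Phi\leq32n$ and (\ref{rho}). Note that
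\[ X(\theta,n)-X(\theta,0)=n\sin\theta\cos\theta\,\big(8.75-55.5n+37(2+n)\cos^2\theta\big). \]
The last factor decreases with $n$, and at $n=\nu$ it equals
\[ Y(\theta)=37(1+\cos\theta)^2-\frac{37}{1+\cos\theta}-46.75. \]
Put $\ell(\theta)=0.35\,\theta+34.432(\theta_0-\theta)$. Then (\ref{master}) gives $S^-\geq Z(\theta)+nG(\theta)$, where
\[ Z(\theta)=4.375\sin2\theta+4.625\sin4\theta+\rho_1\theta,\qquad G(\theta)=Y(\theta)\sin\theta\cos\theta-\ell(\theta). \]

We record some properties of these functions. Both terms of $-Y'=74\sin\theta(1+\cos\theta)+37\sin\theta/(1+\cos\theta)^2$ increase on $[0,\pi/3]$, so $Y$ is concave there. It is also positive. Next, $Z''=-(17.5+148\cos2\theta)\sin2\theta$ changes sign just once on $(0,\pi/3]$, from negative to positive, at a point of $(\pi/4,\alpha_1)$. Put $f_0=Z-m_2(\pi/3-\theta)$. Then $f_0(\alpha_1)=0$ by (\ref{exact}), and
\[ f_0(0.6)=0.575,\quad f_0'(\alpha_1)=-4.761,\quad f_0(\pi/3)=-0.4977,\quad f_0'(\pi/3)=0.565. \]
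Finally, $G>0$ on $[0.5,\alpha_1]$. Indeed $G\geq0.42\,Y-\ell$ on that interval, and this concave function exceeds $3$ at both endpoints.

\smallskip\noindent\textit{Case 2: $\alpha_1\leq\theta\leq\pi/3$.} Put $x=\pi/3-\theta$. Since $-Y'(\alpha_1)>103$, concavity gives $Y\geq11.833+103x$. Concavity also gives $\sin\theta\cos\theta\geq0.433+0.33x$. As $\ell\leq3.4843+34.09x$, we obtain
\[ G\geq1.639+14.4x+33x^2. \]
Suppose $x\geq0.07$. Then $G>2.8$, so $nG$ is positive and at least $4.8(\theta-\alpha_1)$ by (\ref{n lower}). Convexity gives $f_0\geq-4.77(\theta-\alpha_1)$, so $f_0+nG>0$.

Suppose $x\leq0.07$. On this range $f_0''>32$, so $f_0\geq-0.498-0.57x+16x^2>-0.504$. On the other hand,
\[ nG\geq1.72(0.181-x)(1.639+14.4x+33x^2)\geq1.72\big(0.2966+x(0.96-8.43x-33x^2)\big)>0.51. \]
So again $f_0+nG>0$.

\smallskip\noindent\textit{Case 3: $0.6\leq\theta\leq\alpha_1$.} From the inflection point to $\alpha_1$, the convex function $f_0$ lies above its tangent at $\alpha_1$, so it is non-negative. From $0.6$ to the inflection point it is concave with positive end values. Hence $f_0+nG>0$.

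\smallskip\noindent\textit{Case 4: $\theta\leq0.6$.} Here $Z$ is concave and $Z(0)=0$, so $Z(\theta)/\theta$ decreases. It exceeds $11.7$ at $\theta=0.6$ and $15.4$ at $\theta=0.5$. If $\theta\geq0.5$ we are done, since $G>0$. If $\theta\leq0.5$, then $n\leq0.27\theta^2$ and $\theta\,\ell(\theta)<11.1$. So $nG\geq-n\ell>-3\theta$, and $S^->12.4\,\theta>m_1\theta$.\end{proof}

\begin{lemma}\label{touching} Every corner with $a=a_0$ satisfies conclusions {\rm(a)} and {\rm(b)} of Proposition \ref{near}.\end{lemma}

\begin{proof} Conclusion (a) follows from Lemma \ref{five}. For $\theta\geq\theta_0$ it implies (b), since $m_1(\theta-2\pi/5)$ and $m_2(\pi/3-\theta)$ both equal $-2\epsilon$ at $\theta_0$.

Suppose $\theta<\theta_0$. Keep $b$ and $b'$ fixed, and decrease $w$ until the corner is tight. This happens before $\alpha$ or $\alpha'$ reaches $0$. Along the way $1-w\leq\tan\alpha\tan\alpha'\leq w/\tau-1$, so $w\geq w_0$ and $h(w)>0$. The angles $\theta$ and $\Delta$ decrease by (\ref{angles}), while $\Phi$ does not decrease, and $d(N+N')=h(w)\,d\theta$. So $S^-$ decreases.

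If the tight corner has angle at least $0.6$, Lemma \ref{tight} therefore gives $S\geq S^->m_2(\pi/3-\theta)$ for the original corner. Otherwise $n\leq\tan^2(0.3)<0.1$ throughout, so $h(w)>18>m_1$. Then $S^--m_1\theta$ also decreases, and Lemma \ref{tight} gives $S>m_1\theta$.\end{proof}

\subsection{Faces close to the ball} We will use a second formula for $I$. A flag has legs $p=\sqrt{b-a}$ and $z=\sqrt{c-b}$. Its points satisfy $|x|^2=a+p^2s^2+z^2t^2$, where $0\leq t\leq s\leq1$. The means of $s^2$ and $t^2$ over this triangle are $1/2$ and $1/6$. Thus
\begin{equation}\label{area form} I=pzM, \end{equation}
where $M$ is the mean of $K'(|x|^2)$ over the flag, and the mean of $|x|^2$ is $a/2+b/3+c/6$.

\begin{proof}[Proof of Proposition \ref{near}] By Lemma \ref{touching} we may assume that $a_0<a\leq a_1$. We deform each flag of the corner by decreasing $a$ to $a_0$ with $c$ fixed. In a first stage we keep $\delta$ fixed. Then $b$ decreases, since $1/b=\sin^2\delta/a+\cos^2\delta/c$ by (\ref{angles}). If $b$ reaches $b_0$, we continue in a second stage with $b=b_0$ fixed. We claim that in both stages $S-m_1\alpha$ and $S+m_2\alpha$ are strictly increasing functions of $a$.

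In the first stage, regard $I$ as a function of $(a,c,\alpha)$. The argument of $K$ in (\ref{polar}) is $a+(c-a)\cos^2\alpha\sec^2t$. This increases with $a$, decreases with $\alpha$, and is at least $b_0$. Hence Table \ref{values} gives
\[ \partial I/\partial a\geq-\alpha K'(a)>88\alpha,\qquad\partial I/\partial\alpha\leq K(c)-K(a)<30.4,\qquad I>-2.4\alpha. \]
Also $d\alpha/da=-\sin\alpha\cos\alpha/(2a)$, and $1/(2a)<1.13$. Therefore
\[ \sqrt{a_0/a}\;\frac{dN}{da}>\big(88-1.13(30.4+2.4)\big)\alpha>50\alpha>m_2\Big|\frac{d\alpha}{da}\Big|. \]
Since $d\alpha/da<0$ and $S-N$ is constant, the claim holds in this stage.

In the second stage $\alpha$ and $\delta$ increase with $a$, so it suffices to show that $dN/da>m_1\,d\alpha/da$. The derivative $dM/da$ is the mean of $(1-s^2)K''$, which is at least $1905$. So $M$ is at most its value at $a=a_1$. By Lemma \ref{convex}, that value is at most the positive number
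\[ \overline M=K'(a_1)+4310\,(b_0/3+c/6-a_1/2). \]
Differentiating (\ref{area form}) now gives
\[ \sqrt{a_0/a}\;\frac{dN}{da}=pz\left(\frac{dM}{da}-M\Big(\frac1{2p^2}-\frac1{2a}\Big)\right)\geq\frac z{2p}\big(3810p^2-\overline M\big),\qquad\frac{d\alpha}{da}=\frac z{2p}\cdot\frac1{c-a}. \]
We have $3810p^2\geq3810(b_0-a_1)>189$. The function $\overline M+m_1/(c-a_1)$ is convex in $c$, and it is less than $180$ at both $c=c_0$ and $c=D$. This proves the claim.

The Proposition now follows from Lemma \ref{touching}, provided that the two deformed flags still form a corner. By (\ref{angles}), condition (\ref{product}) can be written as
\begin{equation}\label{product2} \frac{D-a}a\,\tan\delta\tan\delta'\geq\frac{D-c}c. \end{equation}
If neither flag enters the second stage, the left side only increases. If both do, both end as the extreme flag, and (\ref{product}) holds because $w\geq w_0$. Suppose that just the first does. For the original flag, (\ref{edge bound}) gives
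\[ c\Big(\frac{D-a}a\tan\delta\Big)^2=\frac{(D-a)^2}a\Big(\frac{c-a}{b-a}-1\Big)\leq\frac{D^2(c/a_0-1)}a+2D-c-\frac{D^2}{a_0}. \]
The right side decreases with $a$, and equality holds for the extreme flag with $a=a_0$. So $\frac{D-a}a\tan\delta$ is at least as large at the end as at the start. Since $\delta'$ is unchanged, (\ref{product2}) persists.\end{proof}

\subsection{Faces far from the ball} For the remaining faces a rough estimate is enough.

\begin{proof}[Proof of Proposition \ref{far}] If $T\geq b$, then $K(T)\geq K(b_0)>K(a_1)$ and $a_1\leq a<T$. So $K(T)>K(a)$ by convexity, and both flags have $N>0$ by (\ref{polar}). We may therefore assume that $c<D$ and $\Delta<\pi/3$.

By (\ref{angles}), $\sin(\alpha-\delta)\leq(\sqrt c-\sqrt a)/(\sqrt c+\sqrt a)<0.0691$, and likewise for the second flag. Hence $\theta<\Delta+0.14<1.19$, and
\begin{equation}\label{far payment} \Phi\cdot(\pi/3-\Delta)\leq\frac{32}L(D-c)(1.19-\theta)<188(D-c)(1.19-\theta). \end{equation}
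By Lemma \ref{convex}, each flag has $M\geq K'(a_1)+3810(b_0/3+c_0/6-a_1/2)>25$. Since $pz=(c-a)\sin\alpha\cos\alpha$, formula (\ref{area form}) gives
\[ N+N'>25(c-a)\sin\theta\cos(\alpha-\alpha'). \]
Put $u=(D-c)/(D-a)$. Condition (\ref{product}) says that $(1-u)\cos(\alpha-\alpha')\geq(1+u)\cos\theta$. In particular $u\leq\tan^2(\theta/2)$, so $1+u\geq u/\sin^2(\theta/2)$. As $c-a=(1-u)(D-a)$, we obtain
\[ N+N'>25(D-a)(1+u)\sin\theta\cos\theta\geq50(D-c)\cos\theta\cot(\theta/2). \]
The function $\cos\theta\cot(\theta/2)=\cot(\theta/2)-\sin\theta$ is convex, and its tangent line at $\pi/4$ shows that it is at least $4.12(1.19-\theta)$. Thus $N+N'>206(D-c)(1.19-\theta)$. Comparing with (\ref{far payment}) gives $S>0$.\end{proof}

\section{A packing showing sharpness}\label{sharp}

We now show that every cell of a packing can attain the bound of Theorem \ref{cell} simultaneously.

\begin{proposition}\label{tiling} There is a packing $\calb$ of $\HH^3$ by balls of radius $r_*$ whose Voronoi cells are all congruent to $\calp$. A discrete cocompact group $\Gamma$ of orientation-preserving isometries acts transitively on its balls, with stabilizers of order $24$. Every packing of radius $r_*$ whose cells are all congruent to $\calp$ is congruent to $\calb$.\end{proposition}

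We use Poincar\'e's polyhedron theorem \cite{EP} in the following form. Suppose the faces of a compact convex polyhedron are paired by orientation-preserving isometries, each carrying the polyhedron to the far side of the image face. A face may be paired with itself by an involution. Suppose that each edge cycle has angle sum $2\pi/q$ for an integer $q$, and that its cycle transformation fixes the edge pointwise. Then the pairings generate a discrete group with the polyhedron as a fundamental domain. The pairing relations and the $q$th powers of the cycle transformations form a complete set of relations.

\begin{proof} The rotation group of $\calp$ has order $24$ and acts simply transitively on faces. Label the vertices of one face $P_0,\ldots,P_4$ cyclically, so that $P_0$ lies on a four-fold axis and $P_2$ on a three-fold axis. A two-fold axis then passes through the midpoint of $P_3P_4$. Pair the faces of the pyramid with apex $O$ over this pentagon as follows:
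\begin{itemize}
\item the quarter-turn $\mathsf x$ about $OP_0$ takes $OP_0P_4$ to $OP_0P_1$;
\item the order-three rotation $\mathsf y$ about $OP_2$ takes $OP_2P_1$ to $OP_2P_3$;
\item the half-turn $\mathsf z$ about the two-fold axis takes $OP_3P_4$ to itself;
\item the half-turn $\mathsf j$ about the pentagon's line of symmetry takes the base to itself, exchanging $P_1$ with $P_4$ and $P_2$ with $P_3$.
\end{itemize}
Each edge of $\calp$ lies on the axis of an equilateral triangle of centers. So $\calp$ has dihedral angles $2\pi/3$, and the pyramid has dihedral angle $\pi/3$ along each base edge.

The edges through $O$ satisfy the cycle conditions, because $24$ copies of the pyramid tile $\calp$. The edges $P_0P_1$ and $P_0P_4$ form a cycle with angle sum $2\pi/3$, whose transformation $\mathsf{jx}$ fixes $P_0P_4$ pointwise. The remaining cycle is
\[ P_1P_2\xrightarrow{\mathsf j}P_4P_3\xrightarrow{\mathsf z}P_3P_4\xrightarrow{\mathsf j}P_2P_1\xrightarrow{\mathsf y}P_2P_3\xrightarrow{\mathsf j}P_3P_2\xrightarrow{\mathsf y^{-1}}P_1P_2. \]
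It has angle sum $2\pi$ and returns each endpoint to itself. So the pyramid is a fundamental domain for the discrete group
\[ \Gamma=\big\langle\mathsf x,\mathsf y,\mathsf z,\mathsf j\ \big|\ \mathsf x^4=\mathsf y^3=\mathsf z^2=\mathsf j^2=\mathsf{zyx}=(\mathsf{jx})^3=1,\ \ \mathsf{jzj}=\mathsf y^{-1}\mathsf{jy}\big\rangle. \]
The $\Gamma$-translates of $\calp$ tile $\HH^3$, and we let $\calb$ consist of their inscribed balls. The axis of $\mathsf j$ passes through the foot of the base, so $\mathsf j(O)$ is the mirror image of $O$ in the base. Hence each Voronoi cell of $\calb$ is contained in the corresponding tile. The cells cover $\HH^3$, so they equal the tiles.

For uniqueness, take a packing whose cells are all congruent to $\calp$, and move it so that $\calp$ is one of them. Call an edge \textit{long} if it ends at a four-valent vertex of a cell. In $\calp$, each trivalent vertex meets at most one long edge. By Lemma \ref{structure}(3), such a vertex lies in exactly four cells and four edges of the Voronoi tessellation, and any two of these edges lie in a common cell. So it meets at most one long edge of the tessellation.

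The pentagon $P_0\cdots P_4$ has only one non-trivial symmetry. Hence the cell on its far side is either $\mathsf j\calp$ or the mirror image of $\calp$ in this face. The vertex $P_3$ meets a long edge of $\calp$ that does not lie in the pentagon, and the mirror image would give it a second one. So the neighboring cell is $\mathsf j\calp$. The same argument applies at every face of every cell, so all cells are $\Gamma$-translates of $\calp$.\end{proof}

\begin{example}\label{seven} We describe a torsion-free subgroup of $\Gamma$. Give $\mathbb F_7^3$ its standard inner product, and let $e=(1,0,1)$ and $f=(2,5,1)$, so that $e\cdot e=f\cdot f=2$. Let the generators act by
\[ \mathsf x(\xi_1,\xi_2,\xi_3)=(-\xi_2,\xi_1,\xi_3),\quad\mathsf z(\xi)=(\xi\cdot e)e-\xi,\quad\mathsf j(\xi)=(\xi\cdot f)f-\xi,\quad\mathsf y=\mathsf{zx}^{-1}. \]
Then $\mathsf x$, $\mathsf y$ and $\mathsf z$ generate the rotation group of a cube. The vector $f$ is the image of $e$ under a rotation about the third axis, so $\mathsf{jx}$ is conjugate to $\mathsf{zx}$ and has order three. The last relation holds because $\mathsf j(e)=(5,1,2)=\mathsf y^{-1}(f)$. We thus have a homomorphism $\Gamma\to\mathrm{SO}_3(\mathbb F_7)$.

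Since $2$ is a square modulo $7$, the image lies in the kernel of the spinor norm. That kernel is $\mathrm{PSL}_2(7)$, of order $168$. The image properly contains a group of order $24$, so it is all of $\mathrm{PSL}_2(7)$. Every element of finite order in $\Gamma$ is conjugate to a power of $\mathsf x$, $\mathsf y$, $\mathsf z$, $\mathsf j$ or $\mathsf{jx}$, and these five keep their orders in the image. So the homomorphism has torsion-free kernel. The quotient of $\HH^3$ by this kernel is a closed orientable manifold, in which $\calb$ projects to a packing by $168/24=7$ balls.\end{example}

\section{Densest packings of space and of manifolds}\label{global}

It remains to pass from cells to densities. For invariant measures this is a standard mass transport argument, as in \cite{BR1}.

\begin{theorem}\label{density}\DensityStatement\end{theorem}

\begin{proof} Let $\mu$ be an invariant probability measure of density $d$, and let $\beta=\pi(\sinh2r_*-2r_*)$ be the volume of a ball. Let $f(p,q)$ be the probability that $p$ lies in a ball of the packing and $q$ lies in the Voronoi cell of that ball. Some isometry exchanges $p$ and $q$, so $f$ is symmetric. Almost every point lies in at most one cell, so $\int f(p,O)\,dp\leq\beta$. By Theorem \ref{cell}, $\int f(O,q)\,dq\geq dv_*$. Hence $d\leq\beta/v_*=d_*$.

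The symmetry group of $\calb$ is discrete and cocompact. So the space of congruent copies of $\calb$ carries a unique invariant probability measure, and its density is $d_*$. Conversely, suppose that $d=d_*$. Then almost surely the packing is non-empty, and any ball that contains $O$ has a cell of volume $v_*$. By invariance the same holds with $O$ replaced by each point of a countable dense set. So almost surely every cell has volume $v_*$. Theorem \ref{cell} and Proposition \ref{tiling} then show that the packing is congruent to $\calb$.\end{proof}

\begin{theorem}\label{manifolds}\ManifoldStatement\end{theorem}

\begin{proof} Shrink the balls to radius $r_*$ and lift them to a packing of $\HH^3$. Choose one lift of each ball. The Voronoi cells of these lifts form a fundamental domain for $\pi_1M$, so $\vol M\geq kv_*$ by Theorem \ref{cell}. By that theorem and Proposition \ref{tiling}, equality holds exactly when the lifted packing is congruent to $\calb$. The balls of $\calb$ touch, so in this case $r=r_*$.

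Equality therefore holds for $M=\HH^3/\Gamma'$ and $k=[\Gamma:\Gamma']/24$, whenever $\Gamma'$ is a torsion-free subgroup of finite index in $\Gamma$. Example \ref{seven} gives one with $k=7$, and residual finiteness gives infinitely many more. Such a manifold has volume $kv_*$. By the previous paragraph it cannot contain $k$ disjoint embedded balls of radius greater than $r_*$, so the maximal density of a packing by $k$ equal balls is $d_*$.\end{proof}

\end{document}
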